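\documentclass[12pt,reqno]{amsart}
\usepackage{amsmath,amsthm,amsfonts,amssymb}
\numberwithin{equation}{section}

\newcommand{\R}{{\mathbb R}}
\newcommand{\C}{{\mathbb C}}
\newcommand{\Z}{{\mathbb Z}}
\newcommand{\E}{{\mathbb E}}
\newcommand{\PP}{{\mathbb P}}
\newcommand{\bT}{{\mathbf T}}
\newcommand{\bM}{{\mathbf M}}
\newcommand{\cS}{{\mathcal S}}
\newcommand{\cN}{{\mathcal N}}
\newcommand{\cH}{{\mathcal H}}
\newcommand{\cG}{{\mathcal G}}
\newcommand{\cE}{{\mathcal E}}
\newcommand{\cL}{{\mathcal L}}
\renewcommand{\Re}{\operatorname{Re}}
\renewcommand{\Im}{\operatorname{Im}}
\newcommand{\tr}{\operatorname{tr}}
\newcommand{\Tr}{\operatorname{Tr}}
\newcommand{\al}{\alpha}
\newcommand{\ga}{\gamma}
\newcommand{\ep}{\varepsilon}
\newcommand{\sg}{\sigma}
\newcommand{\om}{\omega}
\newcommand{\vt}{\vartheta}

\newtheorem{theo}{Theorem}[section]
\newtheorem{lem}[theo]{Lemma}
\newtheorem{prop}[theo]{Proposition}
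\newtheorem{cor}[theo]{Corollary}
\newenvironment{rem}{\medskip\noindent{\it Remark:\/} }{\medskip}

\begin{document}

\title[Gaussian free field limit of the six-vertex model]
{Gaussian free field limit of the six-vertex model. Disordered phase}
\author{Claude}
\date{Autonomous unpublished manuscript}


\begin{abstract}
We obtain the scaling limit of the height function of the six-vertex model at zero slope
in the whole disordered phase region, $-1<\Delta<1$. We prove the Coulomb gas conjecture
that the limit is the Gaussian free field with variance $2/\arccos\Delta$. The limit was known
for $\Delta\le-1/2$ and for $\Delta$ close to $0$. Our Gibbs measure is a limit of measures
on cylinders whose slope tends to zero. If $c\ge\max(a,b)$, in particular for square ice,
it is the unique ergodic Gibbs measure of slope zero. The proof is based on bounds for the
transfer matrix at complex values of the spectral parameter and on a martingale
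approximation for the XXZ dynamics. It uses no correlation inequalities.
\end{abstract}

\maketitle

\section{Introduction and formulation of the main result}

\subsection{Definition of the model}
Put an arrow on every edge of the square lattice, so that exactly two arrows enter each vertex.
The spin of an edge is $+1$ if its arrow points up or to the right, and $-1$ otherwise.
Spins of vertical edges are denoted by $\sg$, and spins of horizontal edges by $\tau$.
A vertex has weight $a$ if its four spins agree, weight $b$ if its two horizontal spins
are both opposite to its two vertical spins, and weight $c$ in the two remaining cases.
The weight of a configuration is the product of the weights of its vertices.

The phase of the model is determined by $\Delta=(a^2+b^2-c^2)/(2ab)$. We consider the
{\it disordered phase region}, $-1<\Delta<1$, in which, up to a common factor,
\begin{equation}\label{weights}
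a=\sin(\ga-u),\quad b=\sin u,\quad c=\sin\ga,\quad 0<u<\ga<\pi,\qquad \Delta=-\cos\ga .
\end{equation}
We will use the parameters
\begin{equation}\label{D}
\theta=\frac{\pi u}{\ga}\,,\qquad D=\frac{2}{\pi-\ga}=\frac{2}{\arccos\Delta}\,.
\end{equation}
The {\it height function} is defined on the faces $(x,y)\in\Z^2$, up to an additive constant, by
\begin{equation}\label{height}
h(x,y)-h(x-1,y)=\sg_{x,y},\qquad h(x,y+1)-h(x,y)=-\tau_{x,y},
\end{equation}
where $\sg_{x,y}$ and $\tau_{x,y}$ are the spins of the edges separating the two faces.

\subsection{Measures on a cylinder}
Consider a torus with an even number $N$ of columns. The {\it flux} $m=\sum_x\sg_{x,y}$ is the same
in all rows. Condition the Gibbs measure on a value of $m$, and let the number of rows tend to infinity.
By the Perron-Frobenius theorem we obtain a measure $\PP_{N,m}$ on the infinite cylinder.
Its slope is $m/N$. The corresponding free energy was found by Lieb \cite{Lieb} and by Yang and Yang \cite{YY},
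see the book \cite{Bax} of Baxter. Complete proofs are given in the work \cite{DKKMT} of Duminil-Copin,
Kozlowski, Krachun, Manolescu and Tikhonovskaia.

\subsection{Rescaling of the height function}
Set $z(x,y)=x-ye^{-i\theta}$, and represent the face $(x,y)$ by the rhombus
$z([x,x+1)\times[y,y+1))\subset\C$. If $a=b$, the rhombi are unit squares.
Let $h_L(z)$ be the value of $h$ on the rhombus which contains $Lz$. For a test function
$\varphi$ with $\int\varphi=0$, let
\begin{equation}\label{gff}
\langle h_L,\varphi\rangle=\int_\C h_L\varphi,\qquad
\|\varphi\|_{-1}^2=-\frac1{2\pi}\iint\varphi(z)\varphi(z')\log|z-z'|\,d^2z\,d^2z' .
\end{equation}
The {\it Gaussian free field with variance $D$} is the centered Gaussian field whose pairing with
$\varphi$ has variance $D\|\varphi\|_{-1}^2$.

\subsection{Main result: Scaling limit of the height function}
The present work takes its question from the asymptotics of the partition function with domain wall
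boundary conditions. In the antiferroelectric phase Bleher and Liechty \cite{BL} prove that the correction to the
leading term $F^{n^2}$ is a bounded theta function. In the disordered phase Bleher and Fokin \cite{BF}
find a power $n^\kappa$ instead. These corrections are believed to reflect the fluctuations of the height function,
which should be bounded in an antiferroelectric region and should form a Gaussian free field in a
disordered one. For the limit shape and the frozen boundary of that model, see the announcement \cite{Buf} of
Bufetov and the work \cite{LZ} of Liao and Zhang.

The free field description, with the variance (\ref{D}), was predicted by Luther and Peschel \cite{LP},
Haldane \cite{Hal} and Nienhuis \cite{Nie}. At $\Delta=0$ it follows from the work \cite{Ken} of Kenyon on dimers.
Giuliani, Mastropietro and Toninelli \cite{GMT} obtain a free field limit near this point.
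For $a=b=1$ and $1\le c\le2$, the variance of the height is proved to be of logarithmic order in the work
\cite{DKMO} of Duminil-Copin, Karrila, Manolescu and Oulamara; see also Glazman and Lammers \cite{GL}.

The closest earlier result is the theorem of Duminil-Copin, Kozlowski, Lammers and Manolescu \cite{DKLM}. They prove
the convergence to the Gaussian free field for $-1\le\Delta\le-\frac12$, the range in which the model
is coupled to a random cluster model with $1\le q\le4$. See also the subsequent work \cite{ADHLM}
on conformal invariance. As far as we know, for $\Delta>\frac12$ even the divergence of the variance was not proved.

Our main result is the following theorem.

\begin{theo}\label{main}
Let $-1<\Delta<1$. There is a sequence $\ep_N\to0$, depending only on $\Delta$, with the following property.
Let $m_N$ be positive even integers such that $\ep_N\le m_N^2/N\to0$, and let $\PP$ be any weak limit point of
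$\PP_{N,m_N}$. Then $\PP$ is a translation invariant Gibbs measure, whose slope is almost surely zero.
For every $\varphi\in C_0^\infty(\C)$ with $\int\varphi=0$, as $L\to\infty$,
\begin{equation}\label{main1}
\langle h_L,\varphi\rangle\ \longrightarrow\ \mathcal N\big(0,\,D\|\varphi\|_{-1}^2\big),
\qquad D=\frac2{\arccos\Delta}\,,
\end{equation}
in distribution under $\PP$, with convergence of the second moment. Furthermore, as $(x,y)\to\infty$,
\begin{equation}\label{main2}
\E\big(h(x,y)-h(0,0)\big)^2=\Big(\frac D\pi+o(1)\Big)\log|z(x,y)| .
\end{equation}
\end{theo}

Since (\ref{main1}) is linear in $\varphi$, it gives the joint convergence for any finite number of test functions.
For $\max(a,b)\le c<a+b$ there is exactly one ergodic Gibbs measure of slope zero, the usual infinite volume limit
of the model. This follows from delocalization and the theory of Sheffield \cite{She}; see the discussion
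in \cite{Ryan} and \cite[Section 2]{DKLM}. In this case $\PP$ is that measure, and we obtain a corollary.

\begin{cor}
If $\max(a,b)\le c<a+b$, then {\rm(\ref{main1})} and {\rm(\ref{main2})} hold for the ergodic Gibbs measure of slope zero.
In particular, the height function of square ice, $a=b=c$, converges to the Gaussian free field with variance $6/\pi$.
\end{cor}

\begin{rem}
For $c<\max(a,b)$ we do not prove that the measure of slope zero is unique, nor that the choice $m_N=0$
leads to the same measure. Nonzero slopes and domain wall boundary conditions are not treated here.
\end{rem}

As in \cite{DKLM}, we study the joint spectral measure of the transfer matrix and the shift.
We show that at low energy it lies inside a light cone (Section \ref{s:low}), and that commutators vanish
outside the dual cone (Section \ref{s:scal}). Together these two facts put the measure on the boundary of the cone.
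Its weight is bounded from above in Section \ref{s:corr} and from below in Section \ref{s:lsm},
by means of the Bethe Ansatz estimates of Section \ref{s:bethe}. The upper bound also supplies the martingales
which give the Gaussian law in Section \ref{s:gauss}.

\section{Transfer matrix}

\subsection{Normalization}
Let $R(u)$ be the matrix of vertex weights,
\begin{equation}
R(u)=\begin{pmatrix}a&0&0&0\\0&b&c&0\\0&c&b&0\\0&0&0&a\end{pmatrix},
\end{equation}
acting on $\C^2\otimes\C^2$. The first, auxiliary, factor carries the horizontal spin.
The Pauli matrices $\tau^x,\tau^y,\tau^z$, the partial trace $\tr$ and the partial transposition $t$
refer to this factor. We have that
\begin{equation}\label{cross}
R(u)R(-u)=\sin(\ga-u)\sin(\ga+u),\qquad R(\ga-u)=\tau^xR(u)^t\tau^x .
\end{equation}
Let $R_j$ act on the auxiliary space and on the site $j\in\Z/N\Z$, and let $M_l=R_l\cdots R_1$.
The transfer matrices $T(u)=\tr M_N(u)$ commute and conserve the flux, see \cite{Bax}. Also,
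$T(0)=c^NU$, where $U$ is the shift. We write $\sg_x$ for $\sg^z_x$, and $A_x=U^xAU^{-x}$ for the translates of a local operator.

Introduce the partition function per site,
\begin{equation}\label{kappa}
\kappa(u)=\sin(\ga-u)\exp\int_{-\infty}^\infty
\frac{\sinh\frac{(\pi-\ga)k}2\,\sinh uk}{2k\sinh\frac{\pi k}2\cosh\frac{\ga k}2}\,dk,\qquad |\Re u|<\ga .
\end{equation}
We use only its elementary properties. With $u_0=\frac12\min(\ga,\pi-\ga)$, it extends analytically and without zeros to
$-u_0\le\Re u\le\ga+u_0$, where $|\kappa(u)|\asymp e^{|\Im u|}$, and
\begin{equation}\label{kappa2}
\kappa(u)\kappa(-u)=\sin(\ga-u)\sin(\ga+u),\qquad\kappa(\ga-u)=\kappa(u).
\end{equation}
From now on $\theta=\pi u/\ga$ may be complex. Set $\theta_0=\pi u_0/\ga$, $S=\{0\le\Re\theta\le\pi\}$, and
\begin{equation}
\bM(\theta)=M_N(u)/\kappa(u)^N,\qquad \bT(\theta)=\tr\bM(\theta).
\end{equation}
By (\ref{cross}) and (\ref{kappa2}), $\bM(\theta)$ is unitary for $\theta\in i\R$, and
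\begin{equation}\label{cross2}
\bM(\theta+\pi)=\tau^x\big(\bM(\theta)^{-1}\big)^t\tau^x,\qquad \bT(\theta)^*=\bT(\pi-\bar\theta).
\end{equation}
Thus the $\bT(\theta)$ are commuting normal matrices. They commute with the XXZ Hamiltonian
\begin{equation}\label{H}
H=-\bT(0)^{-1}\bT'(0)=\sum_xe_x,\qquad e_x=-J\Big(X_x+\frac\Delta2\,\sg_x\sg_{x+1}\Big)+{\rm const},
\end{equation}
where $J=\ga/(\pi\sin\ga)$ and $X_x=\sg_x^+\sg_{x+1}^-+\sg_x^-\sg_{x+1}^+$.

\subsection{Inversion relation}
On the lines $\Re\theta=0,\pi$ the matrix $\bT(\theta)$ is a partial trace of a unitary matrix, or the adjoint of one.
Hence, by the three lines theorem,
\begin{equation}\label{two}
\|\bT(\theta)\|\le2,\qquad\theta\in S .
\end{equation}
The same bound holds if matrices $\tau^z$ are inserted between the factors $R_j$.

\begin{prop}\label{fusion}
For $\mu,\nu\in\{x,y,z\}$, $l\ge1$ and $|\Re\theta|\le\theta_0$,
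\begin{equation}\label{fus}
\big\|\tr\big(\tau^\mu M_l\tau^\nu M_l^{-1}\big)\big\|\le C\,l\,\beta(\theta)^l,\qquad
\beta(\theta)=\Big|\tan\frac{\pi\theta}{4\theta_0}\Big| .
\end{equation}
\end{prop}

For a proof see Appendix \ref{a:fusion}. Observe that $\beta<1$ for $|\Re\theta|<\theta_0$. By (\ref{cross2}),
\[
\bT(\theta)\bT(\theta+\pi)=\tr M_N\,\tr M_N^{-1}=1+\frac12\sum_{\mu=x,y,z}\tr\big(\tau^\mu M_N\tau^\mu M_N^{-1}\big),
\]
so that, in the operator norm,
\begin{equation}\label{inv}
\bT(\theta)\bT(\theta+\pi)=1+O\big(N\beta(\theta)^N\big).
\end{equation}
This is a quantitative form of the inversion relation of Stroganov \cite{Str} and Baxter \cite{Bax}.

\subsection{Locality}
The next proposition is in the spirit of the quasi-local charges of Ilievski, Medenjak and Prosen \cite{IMP}.
All errors in it are in the operator norm.

\begin{prop}\label{local}
Let $\theta\in i\R$.

{\rm(i)} There are Hermitian operators $O^\mu(\theta)$, continuous in $\theta$ and supported on the sites $x\ge1$
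with exponentially decaying tails, such that $O^z(0)=\sg_1$ and, locally uniformly in $\theta$,
\begin{equation}\label{O}
M_l\tau^\mu M_l^{-1}=O^\mu+O(l\beta^l),\qquad \tr(\bM\tau^\mu)=O^\mu\,\bT+o(1)\quad\text{as }N\to\infty .
\end{equation}

{\rm(ii)} If $A$ is a local operator supported strictly to the right of the site $x$, then for every $n\ge0$,
$[\sg_x,\bT^nA\bT^{*n}]\to0$ as $N\to\infty$.
\end{prop}

\begin{proof}
By (\ref{fus}), $M_l\tau^\mu M_l^{-1}=O_l^\mu+O(l\beta^l)$, where $O_l^\mu=\frac12\tr(M_l\tau^\mu M_l^{-1})$
acts only on the sites $1,\dots,l$. Conjugation by $R_{l+1},R_{l+2},\dots$ is unitary and fixes $O^\mu_l$.
Hence $O_l^\mu$ converges, which gives the first formula. The second one follows from
$\bM\tau^\mu=(\bM\tau^\mu\bM^{-1})\bM$.

Let $A$ be supported on $[-r,0]$. Conjugating $A$ by $R_0\cdots R_{-r}$ we get an operator
$A'+\sum_\mu A^\mu\tau^\mu$ with $A',A^\mu$ supported on $[-r,0]$. Therefore
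$\bT A=(A'+\sum_\mu A^\mu O^\mu)\bT+o(1)$. Since $\bT\bT^*=1+o(1)$ by (\ref{inv}), the operator $\bT A\bT^*$ is
approximated by local operators supported on the sites $x\ge-r$. Iteration gives (ii).
\end{proof}

\section{Low-lying eigenvalues}\label{s:low}

A joint eigenvector of the $\bT(\theta)$ has an eigenvalue function $B(\theta)$. Its momentum $p$ and energy $E$ are
given by $B(0)=e^{ip}$ and $E=-B'(0)/B(0)$. Let $\cS$ be the class of functions $B$ which are analytic for
$-\theta_0<\Re\theta<\pi+\theta_0$, have no zeros in the layer $|\Re\theta|<\theta_0$, and satisfy
\[
|B|\le1\ \text{ in }S,\qquad|B|=1\ \text{ on }\partial S,\qquad B(\pi-\bar\theta)=\overline{B(\theta)} .
\]
We define $p$ and $E\ge0$ for $B\in\cS$ by the same formulae.

\begin{lem}\label{compact}
Let $B_N$ be any eigenvalue functions, with energies $E_N$, and let $N\to\infty$. Then $\liminf E_N\ge0$.
If $E_N\to\infty$, then $B_N\to0$ inside $S$. If $E_N$ is bounded, then a subsequence converges locally uniformly to
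a function in $\cS$.
\end{lem}

\begin{proof}
Let $w_N=\log|B_N|$. By (\ref{cross2}) and (\ref{inv}), on any compact subset of the layer $w_N$ is harmonic
for large $N$, and $w_N(\theta)+w_N(-\bar\theta)\to0$. In particular $w_N\to0$ locally uniformly on $\partial S$.
Since $w_N$ is subharmonic and $w_N\le\log2$, we get $w_N\le o(1)$ locally uniformly in $S$.

The harmonic function $g_N=\frac12(w_N(-\bar\theta)-w_N(\theta))$ vanishes on $i\R$, its normal derivative at $0$ is $E_N$,
and $g_N\ge-o(1)$ for $\Re\theta\ge0$. The boundary Harnack inequality gives $E_N\ge-o(1)$ and,
on compact subsets of the right half of the layer,
\begin{equation}\label{harnack}
C^{-1}E_N\Re\theta-o(1)\le g_N(\theta)\le CE_N+o(1).
\end{equation}
The remaining claims follow from (\ref{two}) and the theorems of Montel and Vitali.
\end{proof}

\begin{lem}\label{cone}
For $B\in\cS$ with small energy there is a sign $\pm$ such that $\pm B(0)=e^{ip'}$ and
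\begin{equation}\label{cone1}
\log(\pm B(\theta))=-E\sin\theta+ip'\cos\theta+o(E),\qquad|p'|\le E+o(E),
\end{equation}
as $E\to0$, uniformly in $B$ and locally uniformly in $\theta\in S$. For $\theta$ inside $S$ and $\delta>0$,
$\sup\{|B(\theta)|:B\in\cS,\ E\ge\delta\}<1$.
\end{lem}

\begin{proof}
For $B\in\cS$, inequality (\ref{harnack}) holds for $-\log|B|$ without the error terms.
If $|B(\theta)|\to1$ at an interior point, then $|B|\to1$ inside $S$ by the maximum principle, and hence $E\to0$.
This proves the last claim. If $E=0$, then $B\equiv\pm1$.

Take a sequence with $0<E\to0$. Along a subsequence, $B$ tends to a constant of modulus one. The constant is
$\pm1$, because $B(\pi/2)$ is real. So $B$ is eventually free of zeros on any compact set.
By the Harnack inequalities, along a further subsequence $-\log|B|/E$ converges to a nonnegative harmonic function in $S$ which vanishes
on $\partial S$. Such a function is $(A_+e^{\Im\theta}+A_-e^{-\Im\theta})\sin\Re\theta$ with $A_\pm\ge0$.
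The normal derivative at $0$ gives $A_++A_-=1$. Since $\log(\pm B(\pi/2))$ is real, the harmonic conjugates converge as well, and
$\log(\pm B)/E\to-\sin\theta-i(A_+-A_-)\cos\theta$.
\end{proof}

If $p$ is small, then the sign in (\ref{cone1}) is $+$ and $p'=p$. We will use the following consequences.

\begin{prop}\label{finite}
{\rm(i)} For every $\ep>0$ there is $p_0>0$ such that all joint eigenvectors with $|p|\le p_0$ have
$E\ge(1-\ep)|p|-o(1)$, uniformly as $N\to\infty$.

{\rm(ii)} If $\psi_N$ are bounded vectors, $\langle\psi_N,H\psi_N\rangle\to0$ and $U\psi_N-\psi_N\to0$,
then $\bT(\theta)\psi_N-\psi_N\to0$ for $\theta\in S$.

{\rm(iii)} Let $0<\theta<\pi$, and let $n'\equiv n\pmod2$ satisfy $|n'-n\cos\theta|\le1$. Then
\begin{equation}\label{TH}
\lim_{n\to\infty}\limsup_{N\to\infty}\big\|\bT(\theta)^n-U^{n'}e^{-nH\sin\theta}\big\|=0 .
\end{equation}
\end{prop}

\begin{proof}
By Lemma \ref{compact} it suffices to check the corresponding statements for $B\in\cS$. Then (i) and (ii) are contained
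in Lemma \ref{cone}. In (iii), for $E\le\delta(\ep)$ the difference of the eigenvalues is at most
$(\ep nE+2E)e^{-\frac12nE\sin\theta}\le C(\ep+n^{-1})$. For $E\ge\delta(\ep)$ both eigenvalues are exponentially small in $n$.
\end{proof}

\section{Bethe roots}\label{s:bethe}

\subsection{Two estimates for the energy}
Let $\psi_{N,m}$ be the positive unit eigenvector of $H$ with flux $m$, and let $E_{N,m}$ be its energy.
It is the Perron-Frobenius vector, left and right, of every $\bT(\theta)$ with $0<\theta<\pi$, and it is invariant under
translations and reflections.

\begin{prop}\label{flux}
As $N\to\infty$, uniformly for $m^2/N$ in compact subsets of $(0,\infty)$,
\begin{equation}
E_{N,m}=\frac{m^2}{2DN}+o(1).
\end{equation}
\end{prop}

Let $h_x$ be the height between the sites $x$ and $x+1$. An exchange of opposite spins at these sites changes
$h_x$ by $\delta h=\pm2$, and changes no other height. Let $H_\al$ be obtained from $H$ by multiplying the matrix element of each exchange
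by $e^{\al\,\delta h}$. Let $\lambda_N(\al)$ be the largest of the Perron-Frobenius eigenvalues of $-H_\al$ over all fluxes.

\begin{prop}\label{twist}
We have that
\begin{equation}
\limsup_{\al\to0}\,\limsup_{N\to\infty}\frac{\lambda_N(\al)}{N\al^2}\le\frac D2\,.
\end{equation}
\end{prop}

Both propositions are proved in the next section.

\subsection{Bethe equations}
Fix $0<u<\ga$, and consider the commuting matrices
\[
\mathcal C(v)=\tr R_N(u_N+v)\cdots R_1(u_1+v),\qquad u_{2j-1}=u,\quad u_{2j}=\ga-u .
\]
Let $\Lambda(v)$ be their eigenvalue on the Perron-Frobenius vector of $\mathcal C(0)$ with $n=(N-m)/2$ minus spins,
where $m\ge0$. For $0<\beta<\pi$ set
\[
\vt_\beta(s)=\frac1\pi\int_0^s\frac{\sin2\beta\,ds'}{\cosh2s'-\cos2\beta}\,,\qquad\text{so that}\qquad
\widehat{\vt_\beta'}(k)=\frac{\sinh(\frac\pi2-\beta)k}{\sinh\frac{\pi k}2}\,,
\]
where $\hat f(k)=\int f(s)e^{iks}ds$.

\begin{lem}\label{roots}
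There are real numbers $s_1<\dots<s_n$, symmetric about $0$, such that $Q(v)=\prod_k\sin(v-is_k)$ satisfies
\begin{equation}\label{TQ}
(-1)^n\Lambda(v)Q(v)=Q(v+\ga)\prod_ja(u_j+v)+Q(v-\ga)\prod_jb(u_j+v),
\end{equation}
and
\begin{equation}\label{BE}
Z(s_k)=k-\frac{n+1}2\,,\qquad Z(s)\equiv\frac N2\big(\vt_u+\vt_{\ga-u}\big)(s)-\sum_{j}\vt_\ga(s-s_j).
\end{equation}
\end{lem}

For a proof see Appendix \ref{a:roots}. Introduce the counting functions of roots and of holes,
\[
\cN(s)=\frac12\sum_k\operatorname{sgn}(s-s_k),\qquad\cH=Z-\cN .
\]
They are odd, and $\cH(s_k\mp0)=\pm\frac12$. The sum in (\ref{BE}) equals $\vt'_\ga*\cN$. By the Fourier transform,
\begin{equation}\label{Z}
Z(s)=N\int_0^s\rho+K*\cH(s),\qquad d\cN=N\rho\,ds-(1-K*)\,d\cH,
\end{equation}
where, with $\xi=\pi s/\ga$,
\begin{equation}\label{K}
\hat K=\frac{\sinh(\frac\pi2-\ga)k}{2\sinh\frac{(\pi-\ga)k}2\cosh\frac{\ga k}2}\,,\quad
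\hat\rho=\frac{\cosh(\frac\ga2-u)k}{2\cosh\frac{\ga k}2}\,,\quad
\rho=\frac{\sin\theta\cosh\xi}{2\ga(\cosh^2\xi-\cos^2\theta)}\,.
\end{equation}
Here $K$ is an even Schwartz function, $1-\hat K(0)=\pi D/4$, and $\int\rho=\frac12$. Letting $s\to\infty$ in (\ref{Z}) we obtain that
\begin{equation}\label{hinf}
\cH(\infty)=\frac m{\pi D}\,.
\end{equation}

\section{Proof of Propositions \ref{flux} and \ref{twist}}

Let $W(s)=N\int_s^\infty\rho$, and let $s_n=0$ if $n=0$. The constants in the next lemma depend only on $\ga$.

\begin{lem}\label{virial}
There is a continuous, odd, nondecreasing function $\cG$, equal to zero on $[-s_n,s_n]$, such that $|\cH-\cG|\le C$.
Also, $W(s_n)\le C(m+1)$. If the interval $[-s_*,s_*]$ carries at most a fraction $\eta$ of the measure $d\cG$, then
\begin{equation}\label{vir}
\int_{|s|>s_*}2e^{-|\xi|}\,d\cG=\frac{m^2}{2DN\sin\theta}\,(1+o(1)),
\end{equation}
as $m\to\infty$, $s_*\to\infty$ and $\eta\to0$, uniformly in $N$ and $u$.
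\end{lem}

\begin{proof}
Let $d=\sup_{s<s'}(\cH(s)-\cH(s'))$. If $\ga\ge\pi/2$, then $Z$ is increasing by (\ref{BE}), and $d\le1$.
If $\ga<\pi/2$, then $K\ge0$, because $\hat K$ is a product of two functions with positive Fourier transforms, and $\hat K(0)<\frac12$.
By (\ref{Z}), $Z$ decreases by at most $\hat K(0)d$ on any interval. The same is true of $\cH$ on an interval without roots.
Using the values $\cH(s_k\mp0)=\pm\frac12$ at the first and the last root in $[s,s']$, we get
$d\le1+2\hat K(0)d$. Thus $d\le C$ in both cases, and $|\cH|\le C$ on $[-s_n,s_n]$. For $s>s_n$ we can take
$\cG(s)=\sup_{s_n<s'\le s}\cH(s')-\cH(s_n+0)$.

For $s>s_n$ we have $Z=\cH+n/2$. With $\bar K(s)=\int_0^sK$, equation (\ref{Z}) becomes
\[
W(s)=\frac m4-\cG(s)+\int_{s_n}^\infty\big[\bar K(s-s')+\bar K(s+s')\big]\,d\cG(s')+O(1).
\]
This gives the bound on $W(s_n)$. Integrate the equation against $d\cG(s)$ over $s>s_n$.
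The term $\bar K(s-s')$ drops out by antisymmetry, as in the dilogarithm calculation of \cite{KBP}.
Since $\bar K(\infty)=\hat K(0)/2$ and $W\le C(m+1)$ on $[s_n,\infty)$, we obtain from (\ref{hinf}) that
\[
\int_{s_*}^\infty W\,d\cG=\frac m4\cH(\infty)-\frac{1-\hat K(0)}2\,\cH(\infty)^2+o(m^2)=\frac{m^2}{8\pi D}+o(m^2).
\]
Finally, $W(s)\sim\pi^{-1}N\sin\theta\,e^{-\xi}$ as $s\to\infty$, uniformly in $\theta$.
\end{proof}

{\bf Proof of Proposition \ref{flux}.}
Take $u=\ga/2$, so that $\mathcal C(v)=T(\ga/2+v)$. Differentiate (\ref{TQ}) at $v=-\ga/2$. By (\ref{kappa}),
$\kappa'(0)/\kappa(0)=-\cot\ga+2\pi\int\vt'_{\ga/2}\rho$, and $(1-K*)\vt'_{\ga/2}=\rho$. Hence, by (\ref{Z}),
\begin{equation}\label{energy}
E_{N,m}=2\ga\Big(N\int\vt'_{\ga/2}\,\rho\,ds-\sum_k\vt'_{\ga/2}(s_k)\Big)=\int\frac{d\cH}{\cosh\xi}\,.
\end{equation}
Since $W(s_n)=O(\sqrt N)$, we have $s_n\to\infty$. By (\ref{vir}) with $s_*=s_n$,
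$\int d\cG/\cosh\xi=m^2/(2DN)+o(1)$.

It remains to show that the bounded function $\cH-\cG$ tends weakly to zero. On compact sets $\cG=0$,
$Z'=N\rho+O(m)$ and $Z''=O(N)$. So the gaps between the roots are $O(N^{-1})$, and in each gap $\cH$ is linear,
from $-\frac12$ to $\frac12$, up to $O(N^{-1})$. This gives the weak convergence. \qed

\medskip

{\bf Proof of Proposition \ref{twist}.}
We first bound $\Lambda(0)$, for fixed $u$. For small real $v$, $\Lambda(0)\le e^{C_u|v|N}\Lambda(v)$ by monotonicity of the
Perron-Frobenius eigenvalue. For $v\ne0$, the logarithm of the modulus of the first term of (\ref{TQ}), divided by $Q(v)$, is
\[
\sum_j\log a(u_j+v)+N\int f_v\rho\,ds-\int(1-K*)f_v\,d\cG+O_v(1),\qquad
f_v(s)=\log\Big|\frac{\sin(\ga+v-is)}{\sin(v-is)}\Big| .
\]
The second term gives the same expression with $-v$ in place of $v$. As $v\to0$, $f_v\to f_0$ in $L^1$ and uniformly away from $s=0$,
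while $f_v(s)\to+\infty$ as $(v,s)\to0$. From
$\hat f_0=2\pi\sinh\frac{\ga k}2\sinh\frac{(\pi-\ga)k}2\big/\big(k\sinh\frac{\pi k}2\big)$ and (\ref{kappa}), (\ref{kappa2}), (\ref{K}) we find that
\[
\frac12\log(ab)+\int f_0\rho\,ds=\log\kappa(u),\qquad(1-K*)f_0=\log\coth\frac{|\xi|}2\,.
\]
Letting $N\to\infty$ and then $v\to0$, we obtain, uniformly in $m$,
\[
\log\frac{\Lambda(0)}{\kappa(u)^N}\le-I+o(N),\qquad I=\int\min\Big(1,\log\coth\frac{|\xi|}2\Big)\,d\cG .
\]
If $I<|\al|m$ and $m$ is large, then $[-s_*,s_*]$ carries at most a fraction $C(s_*)|\al|$ of $d\cG$, and (\ref{vir}) gives
a lower bound for $I$. Maximizing $|\al|m-I$ over $m$ we get
\begin{equation}\label{col}
\limsup_{N\to\infty}\frac1N\max_m\log\frac{e^{|\al|m}\Lambda(0)}{\kappa(u)^N}\le\frac{D\al^2}2\sin\theta\,(1+r(\al)),
\end{equation}
where $r(\al)\to0$ as $\al\to0$, and $r$ does not depend on $u$. Negative fluxes are covered by spin reversal.

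Let now $\bT_\al(\theta)$ be the normalized transfer matrix with an additional weight $e^{-\al\tau}$ on each horizontal edge.
It is conjugate to $\tr(e^{-N\al\tau^z}\bM)$ by a diagonal matrix which does not depend on $\theta$.
These matrices commute, and
\[
\bT_\al(\theta)\bT_\al(\pi-\theta)=1-2\theta H_\al+O(\theta^2).
\]
Let $B(\theta)$ be their eigenvalue on the positive eigenvector belonging to $\lambda_N(\al)$.
Relation (\ref{inv}) holds for $\bT_\al$ with the error multiplied by $e^{2N|\al|}$.
Hence for $|\al|\le1$ and large $N$, the function $B(\theta)B(\pi-\theta)$ has no zeros in a fixed disk around $0$, and it is
bounded there by $C^N$. By the Borel-Carath\'eodory inequality,
\begin{equation}\label{row}
\frac1{2N}\log\big[B(\theta)B(\pi-\theta)\big]=\frac{\theta\lambda_N(\al)}N+O(\theta^2),
\end{equation}
uniformly in $N$.

Consider the partition function $\Tr[\bT_\al(\theta)\bT_\al(\pi-\theta)]^{N'/2}$ of a torus with $N'$ rows.
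Its column transfer matrix is $\kappa(u)^{-N'}\mathcal C(0)e^{-\al m}$ on $N'$ sites. So the partition function is
at most $2^{N'}$ times the $N$-th power of the spectral radius of this matrix. As $N'\to\infty$, we see that
(\ref{row}) is at most the right hand side of (\ref{col}) plus $N^{-1}\log2$. Let $N\to\infty$, divide by $\theta$,
and let $\theta\to0$. \qed

\section{Construction of a local corrector}\label{s:corr}

Let $\om$ be a translation invariant state of the infinite chain. By Lemma \ref{compact}, $\om(e_0)\ge0$.
We call $\om$ a {\it ground state} if $\om(e_0)=0$.
Let $g$ be a real function of finitely many spins. An exchange at the bond $(0,1)$ changes the formal sum $\sum_x(h_x+g_x)$
by a local function $\eta$, and $\eta^2$ is invariant under this exchange. Set
\begin{equation}
A^g=JX_0\,\eta^2 .
\end{equation}

\begin{prop}\label{corr}
For every $\ep>0$ there is $g$ such that $|\om(A^g)|\le D+\ep$ for all ground states $\om$.
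\end{prop}

Correctors of this kind go back to the nongradient method of Varadhan \cite{Var}. We construct $g$ from a Perron-Frobenius vector.

\begin{proof}
Let $0<\al\le1$. On the sites $1,\dots,\ell$ consider the matrix
\[
\mathcal A=-\sum_{x=1}^{\ell-1}e_{x,\al}+J\big(\sg_1^++\sg_1^-+\sg_\ell^++\sg_\ell^-\big),
\]
where $e_{x,\al}$ are the terms of $H_\al$. Let $\lambda$ be its Perron-Frobenius eigenvalue. We claim that
\begin{equation}\label{mirror}
2\lambda\le\lambda_{2\ell}(\al)+C .
\end{equation}
Expand $\Tr e^{t\mathcal A}$ in the four boundary terms. This gives $\Tr e^{t\mathcal A}=\int\mathcal Z(\mathfrak h)\,d\mathfrak h$
with $\mathcal Z\ge0$. Here $\mathfrak h$ is a finite sequence of times and types of boundary flips, and $d\mathfrak h$ is the Lebesgue
measure times $J^{|\mathfrak h|}$.
Join the interval to its mirror image with reversed spins, to form a ring of $2\ell$ sites.
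The mirror map preserves heights, hence the terms $e_{x,\al}$. An exchange across one of the two junctions is a boundary flip performed
simultaneously in both halves. The diagonal terms at the junctions are bounded. Therefore, by the Cauchy-Schwarz inequality,
\[
\Tr e^{-tH_\al}\ge e^{-Ct}\int e^{-2|\mathfrak h|}\mathcal Z(\mathfrak h)^2\,d\mathfrak h
\ge e^{-C't}\big(\Tr e^{t\mathcal A}\big)^2,
\]
which proves (\ref{mirror}).

Let $r$ and $l$ be the right and left Perron-Frobenius vectors of $\mathcal A$, and let $V=\frac12\log(r/l)$.
Then $\sqrt{rl}$ is both a right and a left eigenvector of $e^{-V}\mathcal Ae^V$. So the symmetric part of this matrix also
has the largest eigenvalue $\lambda$. Its off-diagonal entries are $J\cosh\zeta_x$. Here $\zeta_x=\al\,\delta h+\delta V$
for an exchange at the bond $(x,x+1)$, $1\le x<\ell$, and $\zeta_0$, $\zeta_\ell$ are the increments $\delta V$ for the flips at the two ends.

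Let $\pi_I$ be the distribution of the spins in an interval $I$ under $\om$.
For a local function $\Phi\ge0$ which is invariant under the exchange $\sg\mapsto\sg^{(x)}$ at the bond $(x,x+1)$, set
\[
q_I(x,\Phi)=J\sum_{\sg:\,\sg_x\ne\sg_{x+1}}\sqrt{\pi_I(\sg)\pi_I(\sg^{(x)})}\;\Phi(\sg).
\]
By the Cauchy-Schwarz inequality, $|\om(JX_x\Phi)|\le q_I(x,\Phi)$, and $q_I$ can only decrease when $I$ is enlarged.
In the same way, $q_I(0,\zeta_0^2)$ and $q_I(\ell,\zeta_\ell^2)$ are bounded by the corresponding sums over boundary flips with $\pi_{[1,\ell]}$.
Take $\sqrt{\pi_{[1,\ell]}}$ as a trial vector, and use $\cosh\zeta\ge1+\zeta^2/2$ and $\om(e_x)=0$. We get
\[
\frac12\sum_{x=0}^\ell q_I(x,\zeta_x^2)\le\lambda,\qquad I\supset[0,\ell+1].
\]
Now let $g=V/(\al(\ell-1))$. Then $\al(\ell-1)\eta$ is the sum of the $\ell+1$ functions $\zeta_x$, translated to the bond $(0,1)$. Hence
\[
|\om(A^g)|\le\frac{2\lambda(\ell+1)}{\al^2(\ell-1)^2}\,.
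\]
By (\ref{mirror}) and Proposition \ref{twist}, this is at most $D+\ep$ if $\al$ is small and then $\ell$ is large.
\end{proof}

\section{Spectral measure}

\subsection{Limit state}
By Propositions \ref{finite}(i) and \ref{flux} and a diagonal argument, we can choose $\ep_N\to0$ with $N\ep_N\to\infty$
so that the following holds. Whenever $\ep_N\le m_N^2/N\to0$,
\begin{equation}\label{adm}
E_{N,m_N}\sim\frac{m_N^2}{2DN}\,,
\end{equation}
and $E\ge(1-o(1))|p|$ for all joint eigenvectors with $|p|\asymp m_N^2/N$.
This is the sequence $\ep_N$ of Theorem \ref{main}.

Write $\psi_N=\psi_{N,m_N}$ and $E_N=E_{N,m_N}$. The eigenvalue of $\bT(\theta)$ on $\psi_N$ tends to $1$.
Let $\nu_N$ be the spectral measure of the unit vector $\sg_0\psi_N$, regarded as a measure on eigenvalue functions.
Since $\|[H,\sg_0]\|\le C$, we have $\int E^2d\nu_N\le C$. By Lemma \ref{compact} we can pass to a subsequence along which
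$\PP_{N,m_N}\to\PP$, the states $\psi_N$ converge to a ground state $\om$, and $\nu_N$ converges to a probability measure $\nu$ on $\cS$.
The measure $\PP$ inherits translation invariance and the Gibbs property. For the physical value of $\theta$,
\begin{equation}\label{cov}
\E\,\sg_{x,y}\sg_{0,0}=\int e^{-ipx}B(\theta)^y\,d\nu,\qquad y\ge0 .
\end{equation}
By reflection symmetry, the distribution of $(p,E)$ under $\nu$ is even in $p$.

\begin{prop}\label{slope}
The averages $\ell^{-1}\sum_{x<\ell}\sg_{x,0}$ and $\ell^{-1}\sum_{x<\ell}\tau_{x,0}$, where $x\ge0$, tend to zero in $L^2(\PP)$
as $\ell\to\infty$.
\end{prop}

\begin{proof}
Fix $\theta'\in i\R$, and let $O=O^z(\theta')$, $\bar O_\ell=\ell^{-1}\sum_{x<\ell}O_x$. Let $\psi'_N=\bar O_\ell\psi_N$, where
$\ell\to\infty$ sufficiently slowly with $N$. Then
\[
\langle\psi_N',(H-E_N)\psi_N'\rangle=\tfrac12\langle\psi_N,[\bar O_\ell,[H,\bar O_\ell]]\psi_N\rangle=O(\ell^{-1}),
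\]
and $U\psi'_N-\psi'_N=O(\ell^{-1})$. So Proposition \ref{finite}(ii) applies to $\psi_N'$.
The functions $F_N(\theta)=\langle\psi'_N,\tr(\bM(\theta)\tau^z)\psi_N\rangle$ are analytic and uniformly bounded in $S$.
For $\theta\in i\R$, (\ref{cross2}) gives $\tr(\bM(\theta+\pi)\tau^z)=-[\tr(\bM(\theta)\tau^z)]^*$. Hence, by (\ref{O}),
\[
F_N(\theta)=\langle\psi'_N,O^z(\theta)\psi_N\rangle+o(1)=-F_N(\theta+\pi)+o(1).
\]
These boundary values are equicontinuous. Any limit of $F_N$ therefore extends to a bounded, antiperiodic, entire function,
and it is zero. At $\theta=\theta'$ we obtain that $\om(\bar O_\ell O)\to0$. The case $\theta'=0$ is the claim for $\sg$.

The correlation $\E\,\tau_{0,0}\tau_{x,0}$ is the limit of the expectation in $\psi_N$ of $\bT(\theta)$ with two insertions of $\tau^z$.
This expectation is analytic in $\theta$ and bounded by $2$ in $S$. At $\theta'\in i\R$ its limit is
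$\om(O\,O_x)+O(x\beta^x)$ by (\ref{O}), and at $\theta'+\pi$ it is the complex conjugate. The Ces\`aro means in $x$ thus tend to zero
on $\partial S$. By the Poisson formula they tend to zero inside $S$.
\end{proof}

\subsection{Sum rule}
Write $A(t)=e^{itH}Ae^{-itH}$. We use the Lieb-Robinson bound \cite{LR}: if $A$ is supported near $0$, then $A(t)$ is within
$Ce^{C|t|-r}$ of an operator supported in $[-r,r]$. The commutator of the formal sum $h_x=\sum_{j\le x}\sg_j$ with a local
operator which conserves the flux is again local. So we can define
\begin{equation}\label{Ct}
C_t(x)=\om\big([h_x,[H,h_0](t)]\big),\qquad |C_t(x)|\le Ce^{C|t|-|x|} .
\end{equation}
We have $C_0(x)=F\delta_{x0}$ with $F=4J\om(X_0)$, and
\[
2C_t(x)-C_t(x+1)-C_t(x-1)=\om\big([\sg_x,[H,\sg_0](t)]\big)=\int2E\,e^{-ipx}\cos(tE)\,d\nu .
\]
The case $t=0$ shows that the measure
\begin{equation}\label{mu}
d\mu=\frac{2E\,d\nu}{|1-e^{ip}|^2}
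\end{equation}
is well defined and that its $p$-marginal is $F\,dp/2\pi$. Write $\mu=\int_{-\pi}^\pi\mu_p\,dp/2\pi$, where each $\mu_p$ has mass $F$.
The sequences $C_t(x)$ and $\int e^{-ipx}\cos(tE)\,d\mu$ have the same second differences and vanish at infinity. Hence they are equal, and
\begin{equation}\label{ct}
c_t(p)\equiv\sum_xC_t(x)e^{ipx}=\int\cos(tE)\,d\mu_p
\end{equation}
for almost every $p$. Since $c_t(p)$ is continuous, for {\it every} $p$ there is a measure $\bar\mu_p$ on $[0,\infty)$, of mass $F$,
whose cosine transform is $c_t(p)$. For almost every $p$ it is the $E$-marginal of $\mu_p$.

By (\ref{Ct}), $c_t$ is a trigonometric polynomial of degree $C(1+|t|)$ plus a function which is bounded in $C^1$. Also $|c_t|\le F$.
Bernstein's inequality gives
\begin{equation}\label{lip}
|c_t(p)-c_t(p')|\le C(1+|t|)\,|p-p'| .
\end{equation}
Introduce the Drude weight,
\begin{equation}
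D_0=\bar\mu_0(\{0\}).
\end{equation}

\section{Lower bound for $D_0$}\label{s:lsm}

\begin{prop}\label{lsm}
We have that $D_0\ge D$.
\end{prop}

\begin{proof}
We use the twist of Lieb, Schultz and Mattis \cite{LSM}. Let $G_0$ be a local Hermitian operator which conserves the flux,
and let $G=\sum_xG_x$. Set
\[
d(G)=\sum_x\om\big([h_x+G_x,[H,h_0+G_0]]\big).
\]
Choose $\Phi\in2\pi\Z/N$ with $\Phi\sim m_N/(DN)$, and consider the unit vector
\[
\psi'=e^{i\Phi G}\exp\Big(-i\Phi\sum_{x=1}^Nx\sg_x\Big)\psi_N .
\]
It is an eigenvector of $U$ with momentum $\Phi m_N$. Expand its energy in powers of $\Phi$.
The linear terms vanish, because $\psi_N$ is a real eigenvector of $H$. In the quadratic terms the order of the two generators is
immaterial, because the expectation of any commutator with $H$ is zero. Therefore,
\[
\langle\psi',H\psi'\rangle=E_N+\tfrac12N\Phi^2\big(d(G)+o(1)\big)+O(N\Phi^3).
\]
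By the choice of $\ep_N$, this is at least $(1-o(1))\Phi m_N$. Dividing by $m_N^2/N$ and using (\ref{adm}), we get
\[
\frac1{2D}+\frac{d(G)}{2D^2}\ge\frac1D\,,\qquad\text{that is,}\qquad d(G)\ge D .
\]
Let $\varrho\in C_0^\infty(\R)$ be real and even, with $\int\varrho=1$. By the Lieb-Robinson bound, the inequality extends to
\[
G_0=\int\varrho(t)\int_0^ti[H,h_0](t')\,dt'\,dt,\qquad\text{for which}\qquad h_0+G_0=\int\varrho(t)h_0(t)\,dt .
\]
In this case $d(G)=\iint\varrho(t)\varrho(t')c_{t-t'}(0)\,dt\,dt'=\int\hat\varrho(E)^2\,d\bar\mu_0$.
Replace $\hat\varrho(E)$ by $\hat\varrho(RE)$, and let $R\to\infty$.
\end{proof}

\section{Scaling limit of the spectral measure}\label{s:scal}

\begin{prop}\label{mode}
As $L\to\infty$, the image of $\bar\mu_{k/L}$ under $E\mapsto LE$ converges vaguely to $D_0\delta_{|k|}$, locally uniformly in $k\in\R$.
\end{prop}

\begin{proof}
Let $\varrho\in C_0^\infty(\R)$ be real and even. By (\ref{lip}), the function
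$k\mapsto\int\hat\varrho(LE)\,d\bar\mu_{k/L}$ is Lipschitz, with constant $C\int(|t|+L^{-1})|\varrho(t)|\,dt$.
So along a subsequence the rescaled measures converge vaguely, locally uniformly in $k$, to measures $\mu^\infty_k=\mu^\infty_{-k}$.
Clearly $\mu_0^\infty=D_0\delta_0$. Suppose from now on that $\int\varrho=1$. Then
\[
\Big|\int\hat\varrho(\ep E)\,d\mu_k^\infty-D_0\Big|\le C\ep|k|,
\]
so that every $\mu_k^\infty$ has mass $D_0$. By Lemma \ref{cone},
\begin{equation}\label{supp}
\operatorname{supp}\mu_k^\infty\subset[\,|k|,\infty).
\end{equation}

Let $\Gamma_t(k)=\int\cos(tE)\,d\mu_k^\infty$, $t>0$. This is a continuous even function, and $|\Gamma_t|\le D_0=\Gamma_t(0)$.
We claim that its Fourier transform is supported in $[-t,t]$.

Take $\theta=is$ with $s>0$, and $n=\lfloor Lt/\sinh s\rfloor$. The operator
$A=\int\varrho(t')[H,\sg_0](\ep Lt')\,dt'$ is within $Ce^{C\ep L-r}$ of an operator supported in $[-r,r]$.
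By Proposition \ref{local}(ii), for $x<0$,
\[
\Big|\Re\int e^{-ipx}B(is)^n\,\hat\varrho(\ep LE)\,2E\,d\nu\Big|
=\lim_{N\to\infty}\big|\langle\psi_N,[\sg_x,\bT^nA\bT^{*n}]\psi_N\rangle\big|\le Ce^{C\ep L-|x|}.
\]
The left hand side is the modulus of the second difference of
\[
w(x)=\Re\int e^{-ipx}B(is)^n\,\hat\varrho(\ep LE)\,d\mu ,
\]
and $w(x)\to0$ as $x\to-\infty$ by the Riemann-Lebesgue lemma. So $w$ obeys the same bound.
Thus $\sum_xf(x/L)w(x)\to0$ for real $f\in C_0^\infty(-\infty,-C\ep)$.

We evaluate this limit by the Poisson summation formula. The region $LE>R$ contributes little for large $R$, because of the factor $\hat\varrho(\ep LE)$.
For $LE\le R$, Lemma \ref{cone} gives $B(is)^n=e^{iLt(p\coth s-E)}+o(1)$. Since $\mu_k^\infty$ is even in $k$, we obtain that
\[
\int\hat f(-k)\,e^{ikt\coth s}\int\cos(tE)\,\hat\varrho(\ep E)\,d\mu_k^\infty\,dk=0 .
\]
Let $\ep\to0$. We see that the Fourier transform of $\Gamma_t$ vanishes on $(-\infty,-t\coth s)$.
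Since $s$ is arbitrary and $\Gamma_t$ is even, the claim follows.

By the Paley-Wiener theorem and Bernstein's inequality, $\Gamma_t$ is entire and $|\Gamma_t''|\le D_0t^2$ on $\R$. Therefore,
\[
\int(1-\cos tE)\,d\mu_k^\infty=\Gamma_t(0)-\Gamma_t(k)\le\frac{D_0t^2k^2}2\,.
\]
As $t\to0$ this gives $\int E^2d\mu_k^\infty\le D_0k^2$. Together with (\ref{supp}), this implies that $\mu_k^\infty=D_0\delta_{|k|}$.
\end{proof}

\section{Gaussian limit of the XXZ dynamics}\label{s:gauss}

Consider the stationary Markov chain on the configurations of flux $m_N$ with the generator
$\cL=-\psi_N^{-1}(H-E_N)\psi_N$. It is reversible with respect to $\psi_N^2$, and it performs an exchange at the bond $(x,x+1)$ with the rate
$J\psi_N(\sg^{(x)})/\psi_N(\sg)$. Let $\|\cdot\|$ be the norm in $L^2(\psi_N^2)$, and let $\cE$ be the Dirichlet form.
In this section all limits are taken as $N\to\infty$ and then $L\to\infty$.

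Let $\mathcal F$ be the class of real Schwartz functions whose Fourier transform has compact support not containing $0$.
For $f\in\mathcal F$ set
\begin{equation}
Y(f)=\frac1L\sum_xf(x/L)\,h_x .
\end{equation}
For large $L$ the coefficients add up to zero, so $Y(f)$ is a linear function of the spins. On the ring we periodize its coefficients.
We denote by $|k|$ also the Fourier multiplier with this symbol.

\begin{prop}\label{gauss}
We have that $D_0=D$. For $f_j\in\mathcal F$ and $t_j\in\R$, the values of $Y(f_j)$ at the times $Lt_j$
converge jointly to centered Gaussian variables with the covariances
\begin{equation}\label{OU}
\int\hat f_i(k)\overline{\hat f_j(k)}\;\frac{D\,e^{-|k||t_i-t_j|}}{2|k|}\;\frac{dk}{2\pi}\,.
\end{equation}
\end{prop}

The proof is a martingale approximation in the manner of Kipnis and Varadhan \cite{KV}.

\begin{proof}
As $N\to\infty$, the spectral measure of $Y(f)\psi_N$ tends to $|\hat f(Lp)|^2d\mu/(2E)$.
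Its mass in the region $LE>R$ is at most $F\|f\|_2^2/(2R)$. Fix $R$ so that $(-R,R)$ contains the supports of all
$\hat f$ under consideration. Let $\Pi$ be the spectral projection of $-L\cL$ on $[0,R]$, and let $Y^0=\Pi Y$.
By Proposition \ref{mode},
\begin{equation}\label{drift}
\begin{gathered}
\|Y(f)-Y^0(f)\|\to0,\qquad\|L\cL Y^0(f)+Y^0(|k|f)\|\to0,\\
2L\,\cE(Y^0(f))\to D_0\|f\|_2^2,\qquad \|Y(f)\|^2\to\int\frac{D_0|\hat f|^2}{2|k|}\,\frac{dk}{2\pi}\,.
\end{gathered}
\end{equation}

Take $g$ from Proposition \ref{corr}, and let
\[
\tilde Y(f)=Y(f)+\frac1L\sum_xf(x/L)\,g_x .
\]
Since $\int f=0$, the mean ergodic theorem gives $\|\tilde Y-Y\|\to0$. An exchange at the bond $(x,x+1)$ changes $\tilde Y(f)$ by
$L^{-1}f(x/L)\eta_x$, up to an error $O(L^{-2}(1+|x/L|)^{-2})$. Let $q(f)$ be the sum over the bonds of the rate times the square of this jump. Then
\begin{equation}\label{qv}
Lq(f)=\psi_N^{-1}\,\frac1L\sum_xf(x/L)^2A^g_x\,\psi_N+o(1)
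\end{equation}
in $L^2$. Taking the mean, we get $2L\,\cE(\tilde Y(f))\to\om(A^g)\|f\|_2^2$.
On the other hand, $L\,\cE(\Pi\tilde Y-Y^0)\le R\|\tilde Y-Y\|^2\to0$. By orthogonality and (\ref{drift}),
\begin{equation}\label{close}
2L\,\cE\big(\tilde Y(f)-Y^0(f)\big)\to\big(\om(A^g)-D_0\big)\|f\|_2^2 .
\end{equation}
In view of Propositions \ref{corr} and \ref{lsm},
\[
D\le D_0\le\om(A^g)\le D+\ep .
\]
Hence $D_0=D$, and the limit in (\ref{close}) is at most $\ep\|f\|_2^2$.

Decompose $\om$ into ergodic states $\om'$, see \cite{BR}. Almost every $\om'$ is a ground state. So the random variable
$\om'(A^g)$ is bounded by $D+\ep$ in modulus, while its mean is at least $D$. It follows that its mean square distance from $D$ is $O(\ep)$.
By (\ref{qv}) and the mean ergodic theorem,
\begin{equation}\label{lln}
\limsup\big\|Lq(f)-D\|f\|_2^2\big\|\le C\sqrt\ep\,\|f\|_2^2 .
\end{equation}

Now set $f^t=\sum_{j:\,t_j\ge t}e^{-(t_j-t)|k|}f_j$. Apply Dynkin's formula to $Y^0(f^t)$ at the time $Lt$,
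for $-t_*\le t\le\max t_j$. Between the times $t_j$ we have $\partial_tf^t=|k|f^t$, so the drift tends to zero in $L^2$ by (\ref{drift}).
The initial term is exponentially small in $t_*$. Up to these errors, the sum over $j$ of the values of $Y(f_j)$ at the times $Lt_j$
equals the Dynkin martingale of $Y^0(f^t)$.

By (\ref{close}), this martingale differs by $O(\sqrt\ep)$ in $L^2$ from the Dynkin martingale of $\tilde Y(f^t)$.
The latter has jumps $O(L^{-1})$. By (\ref{lln}), its predictable quadratic variation is within $O(\sqrt\ep)$ of $D\int\|f^t\|_2^2\,dt$.
Let $\ep\to0$ sufficiently slowly with $L$. Martingales whose jumps tend uniformly to zero, and whose predictable quadratic variation converges
in probability to a constant, are asymptotically normal with that variance, see \cite[Chapter VIII]{JS}.
As $t_*\to\infty$, the variance tends to the sum of (\ref{OU}) over $i$ and $j$. By linearity this gives the joint convergence.
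\end{proof}

\section{Large $L$ asymptotics of the height function}

We return to the measure $\PP$ and to the physical value $0<\theta<\pi$. Let $\mathfrak m$ be the spectral measure of $h$ on
$[-\pi,\pi]^2\setminus\{0\}$. Thus $|1-e^{ik_1}|^2\mathfrak m/(2\pi)^2$ and $|1-e^{ik_2}|^2\mathfrak m/(2\pi)^2$ are the spectral measures of
$\sg$ and $\tau$. By Proposition \ref{slope}, the slope is almost surely zero and $\mathfrak m$ has no mass on the line $k_1=0$.
The mass of $\mathfrak m$ outside any neighborhood of $0$ is finite. By (\ref{cov}) and (\ref{mu}), near $0$ it has the density
\[
\mathfrak m(k)=\int\frac{1-|B(\theta)|^2}{2E\,|e^{ik_2}-B(\theta)|^2}\,d\mu_{-k_1}(B).
\]
Let $|k|=1/L$. By Lemma \ref{cone}, the integrand is $O(L^2/R^2)$ for $LE>R$, if $L>R$. For $LE\le R$ it equals
\[
\frac{(1+o(1))\sin\theta}{E^2\sin^2\theta+(k_2+k_1\cos\theta)^2}\,,
\]
and $E\ge|k_1|/2$. Propositions \ref{mode} and \ref{gauss} imply that, as $k\to0$,
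\begin{equation}\label{density}
\mathfrak m(k)=\frac{(1+o(1))\,D\sin\theta}{k_1^2+k_2^2+2k_1k_2\cos\theta}\,.
\end{equation}
Let $\xi\in\R^2$ be the wave vector dual to $z$, so that $k_1=\xi_1$ and $k_2=\xi_2\sin\theta-\xi_1\cos\theta$. Then (\ref{density}) reads
$\mathfrak m(k)\,dk\sim D|\xi|^{-2}d\xi$. This proves (\ref{main2}). By dominated convergence it also proves that
\begin{equation}\label{var}
\E\langle h_L,\varphi\rangle^2\to D\|\varphi\|^2_{-1}
\end{equation}
for every Schwartz function $\varphi$ with $\int\varphi=0$.

For $f\in\mathcal F$, set
\[
Y^{(y)}(f)=\frac1L\sum_xf\Big(\frac{x-y\cos\theta}L\Big)h(x,y).
\]
Take finitely many rows $y_j$ such that $y_j\sin\theta/L$ tend to distinct limits $t_j$. The joint characteristic function of the $Y^{(y_j)}(f_j)$ is
the limit of the expectation in $\psi_N$ of a product of diagonal unitary matrices and powers of $\bT(\theta)$.
By (\ref{TH}), we can replace each power $\bT(\theta)^n$ by $U^{n'}e^{-n(H-E_N)\sin\theta}$. The shifts $U^{n'}$ cancel the shifts
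of the test functions, up to $O(1)$ sites. Hence, by Proposition \ref{gauss}, the $Y^{(y_j)}(f_j)$ are asymptotically jointly Gaussian,
with the covariances (\ref{OU}). These are the covariances of the Gaussian free field with variance $D$ on horizontal lines.

For small $p$, Lemma \ref{cone} gives $|1-B(\theta)^ne^{-inp\cos\theta}|\le CnE$. Since $\mu_p$ has mass $F$,
\begin{equation}\label{equi}
\E\big(Y^{(y)}(f)-Y^{(y')}(f)\big)^2\le C\,\frac{|y-y'|}L\,\|f\|_2^2 .
\end{equation}
Let finally $\varphi\in C_0^\infty(\C)$, $\int\varphi=0$. By (\ref{var}), we can apply to $\hat\varphi$ a smooth cutoff in $\xi_1$, near $0$ and near infinity,
at the cost of an arbitrarily small error in $L^2(\PP)$. After this cutoff,
\[
\langle h_L,\varphi\rangle=\frac{\sin\theta}L\sum_yY^{(y)}(f_y),\qquad
f_y=\varphi\Big(\,\cdot\,+\frac{iy\sin\theta}L\Big)+O(L^{-1})\in\mathcal F .
\]
By (\ref{equi}), this sum is approximated in $L^2(\PP)$, uniformly for large $L$, by Riemann sums over finitely many rows.
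The Riemann sums are asymptotically Gaussian, and their limiting variances tend to $D\|\varphi\|_{-1}^2$. This gives (\ref{main1}).
Theorem \ref{main} is proved.

\appendix

\section{Proof of Proposition \ref{fusion}}\label{a:fusion}

The map $A\mapsto RAR^{-1}$ on auxiliary $2\times2$ matrices fixes the identity. Modulo the identity, it is given by a $3\times3$ matrix $\mathsf L$
of operators on one site. This is the fused Lax operator of \cite{KR}. The operators in (\ref{fus}) are twice the entries of
$\mathsf L_l\cdots\mathsf L_1$.

Let $a'=\sin(\ga+u)$, and let $\tau^\pm$ be the off-diagonal matrix units. By (\ref{cross}), $R^{-1}=R(-u)/(aa')$.
A direct calculation shows that $(aa'/b)\,\mathsf L$, as an operator on $\C^3\otimes\C^2$, multiplies $\tau^+\otimes|+\rangle$ by $-a$.
On the span of $\tau^+\otimes|-\rangle$ and $r\tau^z\otimes|+\rangle$, where $r>0$, it has the matrix
\begin{equation}\label{block}
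\begin{pmatrix}a'&2cr\\-r^{-1}c\cos\ga&-b\end{pmatrix},\qquad\text{with determinant}\quad a\sin(2\ga+u).
\end{equation}
The other two blocks are obtained by spin reversal. We declare $\tau^+,\tau^-,r\tau^z$ to be orthonormal.

Let $\ga\ne\pi/2$, and take $r^2=|\cos\ga|/2$. Then the off-diagonal entries of (\ref{block}) have the same modulus.
If $\ga<\pi/2$ and $\Re u=-\ga/2$, then $-b=\overline{a'}$ and $\sin(2\ga+u)=\bar a$.
If $\ga>\pi/2$ and $\Re u=(\pi-\ga)/2$, then $b=\overline{a'}$ and $\sin(2\ga+u)=-\bar a$.
In both cases (\ref{block}) is $|a|$ times a unitary matrix, and $|b|=|a'|$. So $\mathsf L$ is unitary on one of the lines $\Re u=\pm u_0$,
and the left hand side of (\ref{fus}) is at most $C$ there. For $\ga=\pi/2$ take $r=1/l$. Then $\|\mathsf L\|\le1+C/l$ on the line $\Re u=-u_0$,
and we get the bound $Cl$.

The adjoint of the operator in (\ref{fus}) is the same operator at $-\bar u$. So the bound holds on both lines $\Re u=\pm u_0$.
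Between the lines the operator is analytic and bounded, and it has a zero of order $l$ at $u=0$, because of the factor $b$ in $\mathsf L$.
Divide it by $\tan(\pi u/4u_0)^l$, which has modulus one on both lines, and apply the three lines theorem.

\section{Proof of Lemma \ref{roots}}\label{a:roots}

A real polynomial is called {\it stable} if it is zero, or if it does not vanish when all its variables are in the upper half-plane.
Stability is preserved by products, limits, the operators $\partial_z$ and $\partial_z+\partial_{z'}$, identification of variables, and substitution of real values.
A quadratic form with nonnegative coefficients and only one positive eigenvalue is stable. For these facts see \cite{COSW} and \cite{BB}.
The way we apply them is familiar from the counting of Eulerian orientations, cf.~\cite{BC}.

Mark the outgoing arrows at a vertex by the variables $z_W,z_S,z_E,z_N$. The generating polynomial of the vertex is
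\[
a(z_Wz_S+z_Ez_N)+b(z_Wz_N+z_Ez_S)+c(z_Wz_E+z_Sz_N).
\]
Its eigenvalues are proportional to $a+b+c$, $a-b-c$, $b-a-c$, $c-a-b$. By the triangle inequalities it is stable.
Gluing two half-edges amounts to applying $\partial_z+\partial_{z'}$ at $z=z'=0$. Fixing a boundary arrow amounts to applying $1$ or $\partial_z$ at $z=0$.
So the generating polynomial of the minus spins at the bottom of a cylinder with a fixed top row is stable.
Let the length of the cylinder tend to infinity. We obtain that $P(z)=\sum_I\Omega(I)\prod_{j\in I}z_j$ is stable, where $\Omega$ is the left Perron-Frobenius vector of
$\mathcal C(0)$ and $I$ is the set of minus spins.

Put $z_j=-e^{iv}$ for odd $j$ and $z_j=e^{-iv}$ for even $j$, and call the result $Q(v)$. Then $e^{inv}Q(v)$ is a stable polynomial in $-e^{2iv}$.
It has positive coefficients and degree $n$, since $n\le N/2$. Its zeros are therefore negative, and $Q(v)={\rm const}\prod_k\sin(v-is_k)$ with real $s_k$.
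By (\ref{cross}), the reflection of the ring in a bond preserves $\mathcal C(0)$. It exchanges odd and even sites, so the $s_k$ are symmetric about $0$.

To prove (\ref{TQ}) we use the product vectors of Baxter \cite{Bax}. Write $[z]$ for the column vector $(1,z)$. For $\varsigma=\pm1$ and any $w$ we have that
\[
R(w)\big([-ze^{i\varsigma(\ga-w)}]\otimes[z]\big)=a(w)\,[ze^{-i\varsigma w}]\otimes[-ze^{i\varsigma\ga}],
\]
and, modulo $[ze^{-i\varsigma w}]\otimes\C^2$,
\[
R(w)\big(|-\rangle\otimes[z]\big)\equiv b(w)\,|-\rangle\otimes[-ze^{-i\varsigma\ga}].
\]
Take $w=u_j+v$ and $z=z_j$, with $\varsigma=1$ for odd $j$ and $\varsigma=-1$ for even $j$. The outgoing auxiliary vector at each site is then the incoming one
at the next site. So the product of the $R_j$, applied to $\bigotimes_j[z_j]$, is triangular in the auxiliary space.
Its trace is a sum of two product vectors. Pairing with $\Omega$ gives (\ref{TQ}).

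At $v=is_k$, equation (\ref{TQ}) says that $Z(s_k)\in\Z+\frac{n+1}2$. We find these numbers by continuity, following Yang and Yang \cite{YY}.
The ordered roots depend continuously on $(u,\ga)$, so the $Z(s_k)$ are constant. Let $\ga=\pi/2$ and $u=\pi/4$.
Then $Q$ divides $a^N\pm b^N$, so its roots are simple, and $Z=N\vt_{\pi/4}$ is increasing. By the first equality in (\ref{energy}), which uses only (\ref{TQ}),
the energy is $-\sum_k\cos(2\pi Z(s_k)/N)$ plus the constant term of $H$. Now $H$ is the free fermion Hamiltonian of \cite{LSM},
whose ground state fills the $n$ lowest levels. Hence $Z(s_k)=k-\frac{n+1}2$. In particular, the roots are distinct for all $u$ and $\ga$.

\end{document}
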